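\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Closed Reeb orbits on symmetric star-shaped hypersurfaces]{Smith theory and closed Reeb orbits on centrally symmetric star-shaped hypersurfaces in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Closed Reeb orbits, multiplicity conjecture, central symmetry, generating functions, Smith theory}
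\subjclass[2020]{37J46, 53D40, 55M35, 58E05}

\begin{document}

\begin{abstract}
We prove that every non-degenerate centrally symmetric star-shaped hypersurface in $\R^{2n}$ carries at least $\min\{n,9\}$ simple closed Reeb orbits. No convexity, pinching or index condition is imposed. This settles the multiplicity conjecture for such hypersurfaces when $2n\le18$.

In every dimension, we show that if there are finitely many simple closed orbits, then the symmetric ones satisfy the resonance identity of an irrational ellipsoid. Moreover, a total of fewer than $n$ orbits is possible only if at least eight of them are non-symmetric.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and main results}
Let $\Sigma\subset\R^{2n}$, $n\ge2$, be a smooth compact hypersurface which encloses the origin and is transverse to the radial vector field. We call $\Sigma$ \textit{star-shaped}. In coordinates $z=(u,v)\in\R^n\times\R^n$, the form $\frac12(v\,du-u\,dv)$ restricts to a contact form on $\Sigma$, and its closed Reeb orbits are the closed characteristics of $\Sigma$. Closed orbits are counted up to time shift. An orbit is \textit{simple} if it is traversed once. The hypersurface is \textit{non-degenerate} if $1$ is not an eigenvalue of the linearized Poincar\'e map of any closed orbit, simple or iterated.

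An irrational ellipsoid has exactly $n$ simple closed orbits. The \textit{multiplicity conjecture} asserts that every star-shaped hypersurface has at least $n$; see \cite{E90,L02}. Rabinowitz found one orbit \cite{R78}, and the conjecture is known for $n=2$ \cite{CH16,GHHM13}.

For $n\ge3$, lower bounds that grow with $n$ depend on pinching or on control of the Conley--Zehnder indices. Long and Zhu obtained $\lfloor n/2\rfloor+1$ orbits on strictly convex hypersurfaces \cite{LZ02}. \c Cineli, Ginzburg and G\"urel obtained $n$ orbits under dynamical convexity \cite{CGG24}. For non-degenerate $\Sigma$, the conjecture holds under weaker index assumptions \cite{GK16,DLLW24,AM26}; recently Fan and Zhao proved it when all mean indices are at least one \cite{FZ26}. With no assumption on the indices, Abreu, Gutt, Kang and Macarini obtained two orbits in the non-degenerate case \cite{AGKM21}.

We consider \textit{centrally symmetric} hypersurfaces, those with $\Sigma=-\Sigma$. Here the conjecture was proved by Girardi under a pinching condition \cite{G84}, and by Liu, Long and Zhu under strict convexity \cite{LLZ02}. To our knowledge, without conditions of this kind or on the indices, the best lower bound in the non-degenerate symmetric case is still two. Our main result is the following.

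\begin{thm}\label{main}
A non-degenerate centrally symmetric star-shaped hypersurface in $\R^{2n}$ carries at least $\min\{n,9\}$ simple closed Reeb orbits.
\end{thm}

\begin{rem}
(i) For $n\le9$ the bound is attained by irrational ellipsoids, so the multiplicity conjecture holds for this class of hypersurfaces.

(ii) We do not prove the conjecture for $n\ge10$, nor for degenerate hypersurfaces. Remark~\ref{limit} shows that the numerical relations obtained here cannot by themselves give more than nine orbits.
\end{rem}

A simple closed orbit $x$ on $\Sigma=-\Sigma$ is \textit{symmetric} if $x$ and $-x$ have the same image. The other simple orbits come in pairs $\{x,-x\}$. At least one symmetric orbit always exists; see \cite{AM24}. We denote the period, the Conley--Zehnder index and the mean index of $x$ by $T(x)$, $\mu(x)$ and $\hat\mu(x)$. The next two theorems hold in all dimensions.

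\begin{thm}\label{symmetric}
Let $\Sigma$ be non-degenerate and centrally symmetric, with finitely many simple closed orbits. Then the symmetric simple orbits have a common ratio $\hat\mu(x)/T(x)>0$, and
\[
 \sum_{x\ \mathrm{symmetric}}\frac1{\hat\mu(x)}=\frac12 .
\]
The indices of all their iterates have the same parity, and every sufficiently large integer of that parity is the index of exactly one such iterate.
\end{thm}

Unlike Viterbo's resonance identity \cite{V89}, this identity has no signs and does not involve the non-symmetric orbits.

\begin{thm}\label{dichotomy}
Let $\Sigma\subset\R^{2n}$ be non-degenerate and centrally symmetric. Then $\Sigma$ carries at least $n$ simple closed orbits, unless both of the following hold:

\textup{(i)} there are at least two pairs of non-symmetric simple orbits of even index and at least two pairs of odd index;

\textup{(ii)} some non-symmetric simple orbit $x$ has $\mu(x)\equiv n\pmod2$ and $\hat\mu(x)<1$.
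\end{thm}

\subsection{Outline of the proofs}
We use the discrete action functional of Chaperon \cite{C84} in the homogeneous form of Givental \cite{G90}. If there are finitely many simple orbits, the cohomology of its sublevel sets has bounded dimension. The Smith inequality then becomes an equality on arbitrarily long intervals of periods. This device is due to \c Cineli, Ginzburg and G\"urel \cite{CGG24}, who used it under dynamical convexity, and it builds on Shelukhin's work \cite{S22}.

We apply it twice. For large odd primes, it shows that the number of good orbits of index $j$ is eventually $2$-periodic in $j$. For the prime $2$, we apply it after dividing by $\pm1$. The half-period shift then fixes both the periodic and the antiperiodic loops, and the periodic ones already exhaust the Smith inequality. This leaves no room for cancellation among symmetric orbits, and gives Theorem~\ref{symmetric}.

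The constant term in the Morse relations bounds $n$ by a signed count of simple orbits plus an error term. The error is small if, in one of the two parities, there is at most one non-symmetric pair. This gives Theorems~\ref{dichotomy} and~\ref{main}.

Section~\ref{sec:gf} sets up the functional, and Section~\ref{sec:bounds} proves two uniform bounds for it. Section~\ref{sec:index} treats the Morse type numbers. The theorems are proved in Section~\ref{sec:proofs}.

\section{Generating functions and local cohomology}\label{sec:gf}

From now on, $\Sigma$ is non-degenerate and has finitely many simple closed orbits. Central symmetry is used only in Sections~\ref{sec:torsion} and~\ref{sec:proofs}. A number $t>0$ is \textit{regular} if it is not the period of a closed orbit. If $kt$ is regular for some $k\in\N$, then so is $t$.

\subsection{Conley--Zehnder indices}
For a path $\Phi$ in $\Sp(2n)$ starting at the identity, let $\mu_-(\Phi)$ be the lower semicontinuous extension of the Conley--Zehnder index. It is normalized to be $n$ on the flow of a small positive definite quadratic Hamiltonian, and it satisfies $|\mu_-(\Phi^k)-k\hat\mu(\Phi)|\le n$. The index $\mu(\gamma)$ of a closed Reeb orbit is computed using a capping disk in $\Sigma$.

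Let $x$ be simple. Long's iteration formula \cite[Theorem~8.3.1]{L02} gives irrational numbers $\theta_1,\dots,\theta_r\in(0,1)$, with $0\le r\le n-1$, such that
\begin{equation}\label{iteration}
 \mu(x^k)=k\hat\mu(x)+\sum_{i=1}^r\bigl(1-2\{k\theta_i\}\bigr),\qquad k\in\N,
\end{equation}
where $\{\cdot\}$ is the fractional part. The parity of $\mu(x^k)$ depends only on that of $k$. The iterate $x^k$ is \textit{good} if $\mu(x^k)\equiv\mu(x)\pmod 2$. Set $\kappa(x)=1$ if all iterates are good, and $\kappa(x)=2$ if only the odd ones are. Finally, put
\[
 \epsilon(x)=(-1)^{\mu(x)-n-1},\qquad \rho(x)=\hat\mu(x)/T(x).
\]
We call $\rho(x)$ the \textit{ratio} of $x$ and of its iterates. An orbit $\gamma$ of period $t$ and ratio $\rho$ satisfies $|\mu(\gamma)-\rho t|\le n$.

\subsection{The discrete action functional}
A function $F$ on a Euclidean space $E$ is \textit{conical} if it is $C^1$ and positively homogeneous of degree two. It is \textit{regular} if it has no critical point other than $0$. With $D$ the closed unit ball, set
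\[
 A(F)=\{F\le0\}\cap\partial D,\qquad X(F)=(D,A(F)).
\]
We use \v Cech cohomology with coefficients in a field. For regular $F$, Euler's identity shows that $0$ is a regular value of $F|_{\partial D}$, and $X(F)$ has the cohomology of $(E,\{F<0\})$.

\begin{lem}\label{conical}
\textup{(i)} Along a $C^1$-continuous family of regular conical functions $F_\lambda$, the sets $A(F_\lambda)$ are isotopic. For two such families with $F_\lambda<F'_\lambda$ on $\partial D$, one isotopy serves for both.

\textup{(ii)} If $F,F'$ are regular, then $X(F\oplus F')$ has the cohomology of $X(F)\times X(F')$.

For even functions, both statements hold equivariantly with respect to $\pm1$.
\end{lem}

\begin{proof}
Part (i) is the usual isotopy lemma, obtained from a pseudo-gradient field near the zero sets. For (ii), cover both $\{F+F'<0\}$ and the larger set $\{F<0\}\cup\{F'<0\}$ by their intersections with $\{F<0\}$ and $\{F'<0\}$. In both cases the first piece retracts onto $\{F<0\}\times\{0\}$ by scaling the second variable, and similarly for the second piece. The two overlaps coincide. Now apply the Mayer--Vietoris sequence.
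\end{proof}

Let $H$ be the conical function on $\R^{2n}$ with $H^{-1}(1)=\Sigma$. Its flow $\varphi^s$, given by $\dot u=\partial_vH$ and $\dot v=-\partial_uH$, restricts to the Reeb flow on $\Sigma$. The vector field is globally Lipschitz. Hence there is $s_0>0$ such that, for $|s|\le s_0$, there is a conical function $S_s$, smooth away from $0$, with
\[
 \varphi^s(u,v)=(u',v')\iff u'-u=\partial_vS_s(u',v),\quad v-v'=\partial_uS_s(u',v).
\]
We have $S_0=0$ and $\partial_sS_s(u',v)=H(u',v')\ge c\,|(u',v)|^2$ for a constant $c>0$. If $\Sigma=-\Sigma$, then $S_s$ is even.

For a tuple $\mathbf s=(s_1,\dots,s_N)$ with $|s_j|\le s_0$, define on $E_N=(\R^{2n})^{\Z/N}$
\[
 F_{\mathbf s}(z)=\Omega(z)-\sum_jS_{s_j}(u_{j+1},v_j),\qquad
 \Omega(z)=\sum_j\langle v_j,u_{j+1}-u_j\rangle .
\]
The critical points are the sequences with $z_{j+1}=\varphi^{s_j}(z_j)$. Thus $F_{\mathbf s}$ is regular if $|\sum s_j|$ is a regular number.

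Suppose that $s_j=0$. Since
\[
\begin{split}
 &\langle v_j,u_{j+1}-u_j\rangle+\langle v_{j+1},u_{j+2}-u_{j+1}\rangle\\
 &\qquad=\langle v_{j+1},u_{j+2}-u_j\rangle+\langle v_j-v_{j+1},u_{j+1}-u_j\rangle ,
\end{split}
\]
a linear change of variables turns $F_{\mathbf s}$ into the function of the tuple with $s_j$ omitted, plus a non-degenerate quadratic form of index $n$ in $2n$ further variables. Any two tuples with the same sum can be padded with zeros and joined by a segment.

Write $F_t$ for the function of $(t/N,\dots,t/N)$, where $N\ge t/s_0$. By Lemma~\ref{conical}, for regular $t$ the groups
\[
 h^j(t;\K)=H^{j+nN}(X(F_t);\K)
\]
do not depend on $N$. For small $t$, taking $N=1$ shows that $h^*(t;\K)$ is one-dimensional, in degree $n$.

\subsection{Local cohomology}
Fix $N$. As $\partial_tF_t<0$ on $\partial D$, the sets $A(F_t)$ are the sublevel sets of the $C^1$ function $\tau$ defined implicitly by $F_{\tau(z)}(z)=0$. Each closed orbit $\gamma$ of period $t$ gives one critical circle of $\tau$ at level $t$, and there are no other critical points at positive levels. Near this circle $\tau$ is smooth. The kernel of the Hessian of $F_t$ there is spanned by the radial direction and the flow direction, so the circle is Morse--Bott.

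The discrete action of a linear symplectic path $\Phi$, cut into $N$ short pieces, is a quadratic form of index
\begin{equation}\label{linear index}
 nN+\mu_-(\Phi);
\end{equation}
see \cite{V87,RS93,M13}. The linearization of $\varphi^s$ along $\gamma$ is the sum of the linearized Reeb flow on the contact structure and the identity on a symplectic plane. Hence the circle of $\gamma$ has Morse index
\begin{equation}\label{morse index}
 nN+\mu(\gamma)-1 .
\end{equation}

\begin{lem}\label{orientation}
The negative bundle over the circle of $\gamma=x^k$ is orientable if and only if $\gamma$ is good.
\end{lem}

\begin{proof}
Deforming the tuple deforms the bundle, and inserting a zero adds a trivial bundle. We may therefore assume that $2k$ divides $N$. Let $\nu_\sigma$, $\sigma\in\R$, be the negative space at the critical sequence starting at $x(\sigma)$, and orient these spaces continuously in $\sigma$.

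The cyclic shift $R$ of $E_N$ maps $\nu_\sigma$ to $\nu_{\sigma+t/N}$. It either preserves the orientations for all $\sigma$ or reverses them for all $\sigma$. Since $N/k$ is even, $R^{N/k}$ preserves them. But $R^{N/k}$ maps $\nu_0$ to $\nu_{T(x)}$, which is the same space. So the bundle is orientable exactly when $R^{N/k}$ has positive determinant on $\nu_0$.

The fixed subspace of this orthogonal map is the negative space of $x$ with $N/k$ pieces. By \eqref{morse index}, its codimension is congruent to $\mu(x^k)-\mu(x)$ modulo $2$.
\end{proof}

\subsection{Smith theory}
Let $p$ be a prime, and let $\Z_p$ act on a compact finite-dimensional pair $X$ whose cohomology over $\F_p$ is finite-dimensional. We use the following facts \cite[Chapter~VII]{B72}:
\begin{equation}\label{smith}
 \dim H^*(X^{\Z_p};\F_p)\le\dim H^*(X;\F_p),
\end{equation}
and if equality holds, then $H^*_{\Z_p}(X;\F_p)\cong H^*(B\Z_p;\F_p)\otimes H^*(X;\F_p)$ as a module over $H^*(B\Z_p;\F_p)$.

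The next lemma applies to $F_t$, and also to its restriction to the fixed space of a symmetry.

\begin{lem}\label{crossing}
Let $\Z_p$ act orthogonally, preserving the functions $F_t$, and let $t_-<t_+$ enclose one critical level. Assume that $\Z_p$ preserves each critical circle at this level and acts freely on it. Assume also that $H^*_{\Z_p}(X(F_{t_\pm});\F_p)$ is a free $H^*(B\Z_p;\F_p)$-module, with generators counted by the polynomial $P_\pm(\zeta)$. Then
\[
 P_+(\zeta)-P_-(\zeta)=(\zeta^2-1)\sum_C\zeta^{i(C)} .
\]
Here $i(C)$ is the Morse index, and $C$ runs over the critical circles with $\F_p$-orientable negative bundle.
\end{lem}

\begin{proof}
Put $A_\pm=A(F_{t_\pm})$. Each quotient $C/\Z_p$ is a circle, and its negative bundle is $\F_p$-orientable if and only if that of $C$ is. So $H^*_{\Z_p}(A_+,A_-)$ has Poincar\'e polynomial $(1+\zeta)\sum_C\zeta^{i(C)}$. It is finite-dimensional, so every module map from it to a free module vanishes. The sequence of the triple therefore splits into
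\[
 0\to H^*_{\Z_p}(D,A_+)\to H^*_{\Z_p}(D,A_-)\to H^*_{\Z_p}(A_+,A_-)\to0 .
\]
The Poincar\'e series of $B\Z_p$ is $1/(1-\zeta)$, and the formula follows.
\end{proof}

\section{Two uniform bounds}\label{sec:bounds}

\subsection{The dimension of the cohomology}
The first bound is a finite-dimensional version of the uniform vanishing of the symplectic homology of a displaceable domain; compare \cite{GS18,CGG24}.

\begin{pro}\label{bounded}
There is a constant $B$, independent of $\K$, such that $\dim h^*(t;\K)\le B$ for all regular $t$. Moreover, $h^j(t;\K)=0$ unless $|j-\rho(x)t|\le B$ for some simple orbit $x$.
\end{pro}

\begin{proof}
Use $w_j=(u_{j+1},v_j)$ as coordinates on $E_N$, where $N=N_0+N_1$. Choose a smooth loop $\beta:[0,1]\to\R^{2n}$, supported in $(0,1)$, with $\int_\beta v\,du=1$. Let $e\in E_N$ have coordinates $w_j=\beta(j/N_0)$ for $1\le j\le N_0$, and $w_j=0$ otherwise. Write $\Omega(z)=\langle z,Lz\rangle$ with $L$ symmetric.

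For large $N_0$, the vector $Le$ is supported in the first $N_0$ coordinates, and $|Le|^2=O(1/N_0)$. Also $\Omega(e)\to1$ as $N_0\to\infty$. Neither quantity depends on $N_1$. Fix $N_0$ with
\[
 \Omega(e)-\frac{|Le|^2}{cs_0}\ge\frac12,
\]
and put $C_0=N_0s_0$.

Let $t',t$ be regular with $t>t'+C_0$, and let $N_1$ be large. Let $\mathbf s'$ consist of $N_0$ zeros followed by $N_1$ entries $t'/N_1$. Let $\mathbf s$ consist of $N_0$ entries $s_0$ followed by $N_1$ entries $(t-C_0)/N_1$. For $y=z+\lambda e$ we have
\[
 \Omega(y)=\Omega(z)+2\lambda\langle y,Le\rangle-\lambda^2\Omega(e).
\]
Using $S_{s_0}(w)\ge cs_0|w|^2$ and completing the square in the first $N_0$ coordinates of $y$, we obtain
\[
 F_{\mathbf s}(z+\lambda e)\le F_{\mathbf s'}(z)-\lambda^2/2 .
\]
Hence the radial projection of $(1-\lambda)z+\lambda e$, $0\le\lambda\le1$, contracts $A(F_{\mathbf s'})$ inside $A(F_{\mathbf s})$.

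Deform both tuples linearly to the uniform ones. By Lemma~\ref{conical}(i), the restriction map $h^*(t)\to h^*(t')$ is zero. So $h^*(t)$ is a quotient of $H^{*+nN-1}(A(F_t),A(F_{t'}))$.

For $t>C_0+1$, choose $t'>t-C_0-1$. The number of closed orbits with period in $(t',t)$ is bounded independently of $t$. By \eqref{morse index}, each such orbit $\gamma$ contributes at most two dimensions, in degrees $\mu(\gamma)$ and $\mu(\gamma)+1$. For $t\le C_0+1$, argue in the same way starting from a small $t'$. Both assertions follow.
\end{proof}

\subsection{Torsion in the equivariant cohomology}\label{sec:torsion}
Here $\Sigma=-\Sigma$ and the coefficients are $\F_2$. Let $G=\{\pm1\}$, so that $H^*(BG)=\F_2[a]$. For an even conical function $F$ on $E$, set
\[
 M(F)=H^*_G(X(F)).
\]
Let $\ell(F)$ be the dimension of its torsion submodule, and let $e(F)$ be the least $e$ such that $a^e$ annihilates that submodule. Both are unchanged by even regular homotopies, and by adding a non-degenerate quadratic form to a regular $F$.

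For regular $F$, the module $M(F)$ is finitely generated. The exact sequence of the pair shows that it has rank one, and that
\begin{equation}\label{coker}
 \ell(F)=\dim\coker\bigl(H^*(\mathbb P(E))\to H^*(A(F)/G)\bigr),
\end{equation}
where $\mathbb P(E)$ is the real projective space. Write $\ell(t)=\ell(F_t)$ for regular $t$. This does not depend on $N$.

The second bound is an analogue of the boundary depth estimates in \cite{KS21,S22,A22}. The restriction to hyperplanes in its proof goes back to Givental \cite{G90}.

\begin{pro}\label{torsion}
For every regular $t$, we have $e(F_t)\le2n$ and $\ell(t)\le2nB$.
\end{pro}

\begin{proof}
Let $E'\subset E$ be a hyperplane. The double cover $E\setminus E'\to(E\setminus E')/G$ is trivial, so $a$ annihilates $H^*_G(D,A(F)\cup(D\cap E'))$. Hence $a$ annihilates the kernel and the cokernel of $M(F)\to M(F|_{E'})$. It follows that
\begin{equation}\label{hyperplane}
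 e(F)\le e(F|_{E'})+1,\qquad e(F|_{E'})\le e(F)+1 .
\end{equation}

Choose a small $\delta>0$ with $t-\delta$ regular. Let $\mathbf s$ and $\mathbf s'$ be tuples with sums $t$ and $\delta-t$, and let $\mathbf s\mathbf s'$ be their concatenation. It has sum $\delta$, so $e(F_{\mathbf s\mathbf s'})=e(F_\delta)=0$. The functions $F_{\mathbf s\mathbf s'}$ and $F_{\mathbf s}\oplus F_{\mathbf s'}$ agree on the subspace $\{u_1=u'_1\}$, which has codimension $n$. Thus \eqref{hyperplane} gives
\[
 e(F_{\mathbf s}\oplus F_{\mathbf s'})\le2n .
\]

By Lemma~\ref{conical}(ii) and the K\"unneth formula over $\F_2[a]$ (see \cite{AP93}), the module $M(F_{\mathbf s})\otimes_{\F_2[a]}M(F_{\mathbf s'})$ embeds in $M(F_{\mathbf s}\oplus F_{\mathbf s'})$. Since $M(F_{\mathbf s'})$ has a free summand, we get $e(F_t)\le2n$.

By the Gysin sequence, $M(F_t)/aM(F_t)$ embeds in $H^*(X(F_t))$. So $M(F_t)$ has at most $B$ generators, and $\ell(t)\le2nB$.
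\end{proof}

\section{Index iteration and Morse type numbers}\label{sec:index}

\subsection{Recurrence}
Let $x_1,\dots,x_b$ be the simple orbits. We need a weak form of the common index jump theorem \cite{LZ02}. A subset of $(0,\infty)$ is \textit{relatively dense} if it meets every interval of some fixed length.

\begin{lem}\label{recurrence}
Let $K\in\N$, let $Q\in\N$ be even, and let $\delta>0$. For a relatively dense set of $L>0$, there are $k_1,\dots,k_b\in Q\N$ such that $|k_iT(x_i)-L|<\delta$ and
\[
 \mu(x_i^{k_i+l})=\mu(x_i^l)+d_i,\qquad1\le l\le K .
\]
Here $d_i$ is the integer nearest to $\rho(x_i)L$, and it is even.
\end{lem}

\begin{proof}
Consider the numbers $L/(QT(x_i))$ and $L\theta/T(x_i)$, where $\theta$ runs over the numbers in \eqref{iteration} for $x_i$. By Kronecker's theorem, they are all as close to integers as we wish for a relatively dense set of $L$. Let $k_i$ be the multiple of $Q$ nearest to $L/T(x_i)$. Then each $k_i\theta$ is close to an integer. By \eqref{iteration}, the integer $\mu(x_i^{k_i+l})-\mu(x_i^l)$ is close to $k_i\hat\mu(x_i)$, and hence to $\rho(x_i)L$. It is even because $k_i$ is.
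\end{proof}

\subsection{Periodicity of the Morse type numbers}
Let $c_j$ be the number of good closed orbits of index $j$.

\begin{pro}\label{periodic}
All mean indices are positive. There are integers $D_+$ and $D_-$ such that, for all large $j$, we have $c_j=D_+$ if $j\equiv n+1\pmod2$ and $c_j=D_-$ if $j\equiv n\pmod2$.
\end{pro}

\begin{proof}
Fix a ratio $\rho$ which occurs, and put $\eta=\frac12\min_iT(x_i)$. Let $c_j^\rho(\Theta)$ be the number of good orbits with ratio $\rho$, index $j$ and period less than $\Theta$.

\begin{claim}\label{claim:difference}
There is a constant $B_1$ with the following property. For every $j\in\Z$ and every regular $\Theta>\eta$, there are integers $0\le\alpha,\alpha'\le B$ with
\[
 c^\rho_j(\Theta)-c^\rho_{j+2}(\Theta)=\alpha-\alpha',
\]
where $\alpha=0$ unless $|j-\rho\Theta|\le B_1$, and $\alpha'=0$ unless $|j|\le B_1$.
\end{claim}

Choose an odd prime $p>\Theta/\eta$. Let $P_t(\zeta)$ be the Poincar\'e polynomial of $h^*(t;\F_p)$. If $p$ divides $N$, then the shift by $N/p$ generates a $\Z_p$-action on $X(F_t)$. Its fixed set is $X(F_{t/p})$, formed with $N/p$ pieces. So \eqref{smith} gives $P_t(1)\ge P_{t/p}(1)$ for regular $t$.

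By Proposition~\ref{bounded}, $P_t(1)$ attains its maximum on an open interval $I$ of regular numbers. It is then maximal at all regular points of $p^mI$, for every $m\ge0$. Consequently, equality holds in \eqref{smith} at all regular points of $p^mI$, $m\ge1$.

Apply Lemma~\ref{recurrence} with $Q=2p$, $K=p$ and $\delta$ small. Since the intervals $p^mI$ become arbitrarily long, there are arbitrarily large $L$ as in that lemma with $[L+\eta,L+\Theta]\subset p^mI$ for some $m\geq1$. The orbits with period in this window are exactly the $x_i^{k_i+l}$ with $l\ge1$ and $lT(x_i)<\Theta$. Their multiplicities are prime to $p$, so $\Z_p$ acts freely on their critical circles. Lemmas~\ref{orientation} and~\ref{crossing}, together with \eqref{morse index}, give
\[
 P_{L+\Theta}(\zeta)-P_{L+\eta}(\zeta)=(\zeta^2-1)\sum_{i,l}\zeta^{d_i+\mu(x_i^l)-1},
\]
where the sum is over the good $x_i^l$ of period less than $\Theta$.

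Let $d$ be the integer nearest to $\rho L$, and compare the coefficients of $\zeta^{d+j+1}$. For large $L$, ratios other than $\rho$ do not contribute in this degree. The right side gives $c^\rho_j(\Theta)-c^\rho_{j+2}(\Theta)$. The left side gives $\alpha-\alpha'$, with
\[
 \alpha=\dim h^{d+j+1}(L+\Theta;\F_p),\qquad\alpha'=\dim h^{d+j+1}(L+\eta;\F_p).
\]
Proposition~\ref{bounded} now proves the claim, with $B_1=B+2+|\rho|\eta$.

Suppose that $\rho\le0$, and let $j$ be the largest index of a good orbit of ratio $\rho$. Then $\alpha\ge c_j^\rho(\Theta)\ge1$ for all large $\Theta$. If $\rho<0$, this contradicts $|j-\rho\Theta|\le B_1$. If $\rho=0$, then $c_j^\rho(\Theta)\to\infty$ by Lemma~\ref{recurrence}, which contradicts $\alpha\le B$.

Thus $\rho>0$. For $j>B_1$ and $\Theta$ large, Claim~\ref{claim:difference} gives $c^\rho_j(\Theta)=c^\rho_{j+2}(\Theta)$. Let $\Theta\to\infty$ and sum over $\rho$.
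\end{proof}

By \eqref{iteration}, the good iterates of $x$ contribute on average $2/(\kappa(x)\hat\mu(x))$ orbits to each degree of the parity of $\mu(x)$. Hence
\begin{equation}\label{density}
 D_\pm=\sum_{\epsilon(x)=\pm1}\frac2{\kappa(x)\hat\mu(x)} .
\end{equation}

\subsection{The constant term of the Morse relations}
The positive $S^1$-equivariant symplectic homology over $\Q$ of the domain bounded by $\Sigma$ is one-dimensional in degrees $n+1,n+3,\dots$ and zero in all other degrees. It is the homology of a complex generated by the good orbits; see \cite{GK16,GH18} and compare \cite{V89}. So there are integers $q_j\ge0$, vanishing for very negative $j$, such that
\begin{equation}\label{morse}
 \sum_jc_j\zeta^j=\frac{\zeta^{n+1}}{1-\zeta^2}+(1+\zeta)\sum_jq_j\zeta^j .
\end{equation}

\begin{pro}\label{constant}
We have $D_+=D_-+1$, and
\begin{equation}\label{key}
 n\le\sum_{\kappa(x)=1}\epsilon(x)+D_- ,
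\end{equation}
where the sum is over simple orbits.
\end{pro}

\begin{proof}
For large $j$, the sum $q_j+q_{j-1}$ equals $D_+-1$ if $j\equiv n+1$, and $D_-$ if $j\equiv n$. If these two values were different, the $q_j$ of one parity would tend to $-\infty$. So $D_+=D_-+1$. Moreover, $q_j$ eventually takes a constant value $q_+$ for $j\equiv n+1$ and $q_-$ for $j\equiv n$, with $q_++q_-=D_-$.

Multiply \eqref{morse} by $(-1)^{n+1}$, put $\zeta=-e^{-s}$, and let $s\to0^+$. The right side is
\[
 \frac1{2s}-\frac n2+\frac{q_+-q_-}2+o(1).
\]
The left side is the sum over simple $x$ of $\epsilon(x)\sum_{x^k\,\mathrm{good}}e^{-s\mu(x^k)}$.

Write $\mu(x^k)=k\hat\mu+f_k$. By \eqref{iteration} and equidistribution, the bounded sequence $f_k$ has mean zero, both over all $k$ and over odd $k$. Expanding $e^{-sf_k}$, we see that replacing $\mu(x^k)$ by $k\hat\mu$ changes the sum by $o(1)$. Also,
\[
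 \sum_{k\ge1}e^{-sk\hat\mu}=\frac1{s\hat\mu}-\frac12+o(1),\qquad
 \sum_{k\ge1\ \mathrm{odd}}e^{-sk\hat\mu}=\frac1{2s\hat\mu}+o(1).
\]
Comparing constant terms gives $n=\sum_{\kappa(x)=1}\epsilon(x)+q_+-q_-$. Finally, $q_+-q_-\le D_-$.
\end{proof}

\subsection{The iterates of a single orbit}

\begin{lem}\label{single}
Let $x$ be simple and let $D\in\N$. Suppose that every large integer $j\equiv\mu(x)\pmod2$ is the index of exactly $D$ good iterates of $x$. Then $D=1$.
\end{lem}

\begin{proof}
Write $\kappa=\kappa(x)$, $\hat\mu=\hat\mu(x)$ and $Q=\kappa D$. Counting iterates gives $Q\hat\mu=2$. It suffices to show that $\mu(x^k)=k\hat\mu$ for all good iterates, since then their indices are distinct. This is clear if $r=0$ in \eqref{iteration}, so assume $r\ge1$.

Put $\theta=(\theta_1,\dots,\theta_r)\in\R^r/\Z^r$ and $f(y)=\sum_i(1-2\{y_i\})$. Let $\Gamma$ be the closure of $\Z\theta$, and let $\Gamma^0$ be its identity component. Every coordinate $y_i$ is a non-trivial character of $\Gamma^0$, because $\theta_i$ is irrational. Fix a positive integer $k_0\equiv1\pmod\kappa$, and let $\Gamma'$ be the closure of $\{k\theta\mid k>0,\ k\equiv k_0\bmod Q\}$. It is a finite union of cosets of $\Gamma^0$.

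Call $y\in\Gamma'$ \textit{generic} if $y_i+l\theta_i\ne0$ for all $i$ and all $l\in\kappa\Z$. For generic $y$, define
\[
 m_y(l)=(k_0+l)\hat\mu+f(y+l\theta),\qquad l\in\kappa\Z .
\]
Choose $k\equiv k_0\pmod Q$ large, with $k\theta$ close to $y$. Then $(k-k_0)\hat\mu$ is an even integer, and on any prescribed finite range of $l$ we have $\mu(x^{k+l})=(k-k_0)\hat\mu+m_y(l)$. Hence $m_y$ is integer-valued and takes each value congruent to $\mu(x)$ modulo $2$ exactly $D$ times.

In particular, $f$ is locally constant on $\Gamma'$ away from the hypersurfaces $\{y_i=0\}$. Let $Y$ be a component of one of them. The jump of $f$ across $Y$ is constant along $Y$. We show that it is zero.

First, $Y$ is not contained in $\{y_j=-l\theta_j\}$ for any $j$ and any $l\ne0$. Otherwise $y_i$ and $y_j$ would both be constant on a coset of a subtorus of codimension one in $\Gamma^0$. After clearing denominators, this gives a relation $b_1y_j=b_2y_i$ on all of $\Gamma$, with integers $b_1\ne0$ and $b_2$. Evaluating on $Y$ would give $b_1l\theta_j\in\Z$, which is impossible.

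So we may choose a point of $Y$ which lies on none of these hypersurfaces with $l\neq0$, and on no other component of the sets $\{y_j=0\}$. Take generic $y,y'$ near this point, on opposite sides of $Y$. Then $m_y(l)=m_{y'}(l)$ for all $l\ne0$ in any prescribed finite range. Since $|m_y(l)-(k_0+l)\hat\mu|\le r$, only a fixed finite range of $l$ can produce the value $m_y(0)$, in either sequence. Both sequences take this value $D$ times, so $m_{y'}(0)=m_y(0)$. The jump is zero.

Thus $f$ is constant on each component of $\Gamma'$, away from the hypersurfaces $\{y_i=0\}$. Its mean on each component is zero, since every $y_i$ is uniformly distributed there. Therefore $f(k_0\theta)=0$, as required.
\end{proof}

\section{Symmetric orbits and multiplicity}\label{sec:proofs}

In this section $\Sigma=-\Sigma$. Let $\mathcal S$ be the set of symmetric simple orbits. Each $x\in\mathcal S$ satisfies $x(\sigma+T(x)/2)=-x(\sigma)$.

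\subsection{Proof of Theorem~\ref{symmetric}}
Let $N$ be even, and split $E_N=E^+\oplus E^-$, where $E^\pm=\{z_{j+N/2}=\pm z_j\}$. The restriction of $F_{2t}$ to $E^+$ is twice the function $F_t$ with $N/2$ pieces. Denote the restriction of $F_{2t}$ to $E^-$ by $F^-_t$.

The non-zero critical points of $F_t^-$ correspond to the solutions of $\varphi^t(z)=-z$. They give one Morse--Bott circle for each $x\in\mathcal S$ for which $2t=kT(x)$ with $k$ odd. The group $G$ acts freely on this circle.

Since the functions $S_s$ are even, the Hessian of $F_{2t}$ at such a point splits over $E^+\oplus E^-$. On $E^+$ it is twice the discrete action of $\Psi^k$, where $\Psi$ is the linearized flow along $x$ over $[0,T(x)/2]$. We have $\hat\mu(\Psi)=\hat\mu(x)/2$. By \eqref{linear index} and \eqref{morse index}, the circle has Morse index
\begin{equation}\label{twisted index}
 nN/2+\rho(x)t+O(1)
\end{equation}
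in $E^-$, with an error bounded in terms of $n$ alone.

\begin{step}\label{step:borel}
If $2t$ is regular, then $\ell(2t)\ge\ell(t)+\ell(F_t^-)$.
\end{step}

Let $\beta$ denote the total Betti number over $\F_2$. For a regular even conical function $F$ on $E$, formula \eqref{coker} and the exact sequence of the pair give
\begin{equation}\label{betti}
 \beta(A(F)/G)+\beta(\mathbb P(E),A(F)/G)=\dim E+2\ell(F).
\end{equation}
The shift by $N/2$ is an involution of $\mathbb P(E_N)$ which preserves $A(F_{2t})/G$. Its fixed set is $\mathbb P(E^+)\sqcup\mathbb P(E^-)$. Apply \eqref{smith} to both terms on the left of \eqref{betti}, with $F=F_{2t}$. Then use \eqref{betti} on $E^+$ and on $E^-$. Since $\dim E_N=\dim E^++\dim E^-$, the inequality follows.

\begin{step}\label{step:ratio}
If $\mathcal S\ne\emptyset$, then its elements have a common ratio, and $\sum_{x\in\mathcal S}2/\hat\mu(x)=1$.
\end{step}

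By Proposition~\ref{torsion}, the function $\ell$ attains its maximum on an open interval $I$ of regular numbers. By Step~\ref{step:borel}, it is maximal at every regular point of $J=2^mI$, for all $m\geq0$. Fix $m$, and take $N$ large. Applying Step~\ref{step:borel} once more, we find that $\ell(F^-_t)=0$ whenever $t\in J$ and $2t$ is regular.

For such $t$, the module $M(F_t^-)$ is therefore free on one generator. Call its degree $g(t)$. Apply Lemma~\ref{crossing} to the action of $G$ on $E^-$. At a critical level with $\nu$ circles, it shows that $g$ increases by $2\nu$. It also shows that the indices of these circles are $g,g+2,\dots,g+2\nu-2$, where $g$ is the value before the crossing. Note that $\nu\le|\mathcal S|$.

The interval $J$ contains $|J|\sum_{y\in\mathcal S}1/T(y)+O(1)$ critical circles. Fix $x\in\mathcal S$, and compare the indices of its first and last circles in $J$ by means of \eqref{twisted index}. We obtain
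\[
 \rho(x)\,|J|=2|J|\sum_{y\in\mathcal S}\frac1{T(y)}+O(1),
\]
with an error independent of $m$. Letting $m\to\infty$ gives $\rho(x)=2\sum_{y\in\mathcal S}1/T(y)$. Since $\hat\mu(x)=\rho(x)T(x)$, this proves Step~\ref{step:ratio}.

\begin{step}\label{step:parity}
The set $\mathcal S$ is non-empty, and there is a sign $\epsilon_0$ such that $\epsilon(x)=\epsilon_0$ and $\kappa(x)=1$ for all $x\in\mathcal S$. Every large $j$ with $(-1)^{j-n-1}=\epsilon_0$ is the index of exactly one iterate of a symmetric orbit.
\end{step}

Let $c_j^{\mathcal S}$ be the number of good iterates of symmetric orbits with index $j$. The orbits $x$ and $-x$ have the same indices, so $c_j^{\mathcal S}\equiv c_j\pmod2$. By Proposition~\ref{constant}, one of $D_+$ and $D_-$ is odd; let $\epsilon_0$ be its sign. Then $c_j^{\mathcal S}\ge1$ for all large $j$ with $(-1)^{j-n-1}=\epsilon_0$. In particular, $\mathcal S\ne\emptyset$.

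Averaging over these $j$ and using Step~\ref{step:ratio}, we get
\[
 1\le\sum_{x\in\mathcal S,\ \epsilon(x)=\epsilon_0}\frac2{\kappa(x)\hat\mu(x)}\le\sum_{x\in\mathcal S}\frac2{\hat\mu(x)}=1 .
\]
So $\epsilon(x)=\epsilon_0$ and $\kappa(x)=1$ for all $x\in\mathcal S$, and the average of $c_j^{\mathcal S}$ is one.

Suppose that $c_j^{\mathcal S}\ge2$ for some $j$. The symmetric orbits have a common ratio, so Lemma~\ref{recurrence} gives $c^{\mathcal S}_{j+d}\ge2$ for a relatively dense set of even integers $d$. The average would then exceed one, a contradiction.

Steps~\ref{step:ratio} and~\ref{step:parity} prove Theorem~\ref{symmetric}.\qed

\subsection{Proof of Theorems~\ref{dichotomy} and~\ref{main}}
We may assume that the number $b$ of simple orbits is finite. Let $m=|\mathcal S|\ge1$, and let $k_\pm$ be the number of non-symmetric pairs with $\epsilon=\pm1$. Thus
\[
 b=m+2k_++2k_- .
\]
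Put $\delta_\pm=1$ if $\epsilon_0=\pm1$, and $\delta_\pm=0$ otherwise. Then $\epsilon_0m+\delta_-\le m$.

\begin{claim}\label{claim:pair}
For either sign, if $k_\pm\le1$, then $D_\pm=\delta_\pm+2k_\pm$.
\end{claim}

By Proposition~\ref{periodic} and Step~\ref{step:parity}, the non-symmetric orbits have exactly $D_\pm-\delta_\pm$ good iterates in each large degree of the corresponding parity. If $k_\pm=0$, this number is zero. If $k_\pm=1$, it is twice the contribution of one orbit, and that contribution is $1$ by Lemma~\ref{single}. This proves the claim.

By \eqref{key} and Step~\ref{step:parity},
\begin{equation}\label{count}
 n\le\epsilon_0m+2k_++D_- .
\end{equation}
If $k_-\le1$, then Claim~\ref{claim:pair} and \eqref{count} give
\[
 n\le\epsilon_0m+\delta_-+2k_++2k_-\le b .
\]
If $k_-\ge2$ and $k_+\le1$, then Claim~\ref{claim:pair} gives $D_-=D_+-1\le2k_+\le2k_-$. Again \eqref{count} yields $n\le b$. Hence $b<n$ forces $k_+\ge2$ and $k_-\ge2$. This is condition (i) of Theorem~\ref{dichotomy}.

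Next suppose that (ii) fails, and substitute \eqref{density} into \eqref{key}. The symmetric orbits together contribute $\epsilon_0m+\delta_-\le m$ to the right side. A non-symmetric orbit with $\epsilon=1$ contributes at most $1$. A non-symmetric orbit with $\epsilon=-1$ contributes $2/\hat\mu-1$ if $\kappa=1$, and $1/\hat\mu$ if $\kappa=2$. Both are at most $1$, because $\hat\mu\ge1$. So $n\le b$, and Theorem~\ref{dichotomy} is proved.

Finally, if $b<n$, then $b=m+2k_++2k_-\ge1+4+4=9$. This proves Theorem~\ref{main}.\qed

\begin{rem}\label{limit}
Let $n\ge11$ be odd, and let $\theta_1,\theta_2\in(0,1)$ be irrational with $1/\theta_1+1/\theta_2=2n$. Consider nine index sequences: the sequence $2k$ once, and each of
\[
 2\lfloor k\theta_i\rfloor+1,\qquad 2\lfloor k\theta_i+\tfrac12\rfloor,\qquad i=1,2,
\]
twice. All have the form \eqref{iteration}; for the last one, use the angles $2\theta_i$ and $-\theta_i$ modulo $1$. They give $c_0=2n-2$ and $c_1=4n-2$. For $j\ge2$ they give $c_j=4n+1$ if $j$ is even and $c_j=4n$ if $j$ is odd.

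These numbers satisfy \eqref{morse} with all $q_j\ge0$. They also satisfy Proposition~\ref{periodic} and, with the first sequence regarded as symmetric, Theorem~\ref{symmetric}. We do not know whether a Reeb flow can realize them.
\end{rem}

\end{document}
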